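\documentclass{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\JJ}{\mathbb{J}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qlbar}{\overline{\mathbb{Q}}_\ell}
\newcommand{\kbar}{\overline{k}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
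\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\frD}{\mathfrak{D}}
\newcommand{\Sig}{\Sigma}
\newcommand{\Si}{\Sigma_\infty}
\newcommand{\Sf}{\Sigma_f}
\newcommand{\ph}{\varphi}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\nn}{\mathsf{n}}
\newcommand{\Sht}{\mathrm{Sht}}
\newcommand{\oSht}{\overline{\mathrm{Sht}}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Eis}{\mathrm{Eis}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Orb}{Orb}
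\DeclareMathOperator{\inst}{inst}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dv}{div}

\title[A direct proof of the higher Gross-Zagier formula]{A direct proof of the higher Gross-Zagier formula for shtukas at deeper level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of the higher Gross-Zagier formula over function fields, due to Yun and Zhang at square-free level and to Bieker at deeper level. Hecke operators at $r+1$ auxiliary places make the Heegner-Drinfeld cycles with $r$ legs intersect properly, and we compute the multiplicities as lengths of explicit Artin rings. No Hitchin fibration, perverse sheaf, Lefschetz trace formula or octahedron lemma is needed.
\end{abstract}

\maketitle

\section{Introduction}

Yun and Zhang \cite{YZ17,YZ19} discovered that over a function field the formulae of Waldspurger \cite{Wal85} and Gross-Zagier \cite{GZ86} extend to derivatives of every order. The $r$-th central derivative of the base change $L$-function of a cuspidal representation $\pi$ of $\PGL_2$ is the self-intersection number of a cycle on a moduli space of shtukas with $r$ legs. They treat square-free level, and Bieker \cite{Bie26} allows arbitrary multiplicities at the split places.

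These proofs express both sides as traces on Hitchin-type fibrations and compare the resulting perverse sheaves. The purpose of this paper is to prove the formula, in the generality of \cite{Bie26}, by computing the intersection numbers directly. We use neither the results of \cite{Bie26} nor the formulae of Yun and Zhang.

\subsection{Statement of the main results}

Let $\nu\colon X'\to X$ be a double cover of smooth projective geometrically connected curves over $k=\mathbb{F}_q$, with $q$ odd. Write $F'/F$ for the extension of function fields, $\sigma$ for its involution and $\eta$ for its quadratic character. Let $R\subset X$ and $R'\subset X'$ be the reduced ramification divisors and $\rho=\deg R$. Put $|\omega_X|=q^{2-2g_X}$, where $g_X$ is the genus of $X$.

Let $\Sig=\sum n_x x$ be an effective divisor of degree $N$ with support $\Sf\amalg\Si$. Throughout we impose the generalized Heegner hypothesis:
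\begin{equation}\label{eq:heegner}
\text{the places of $\Sf$ are split, and the places of $\Si$ are inert and have $n_x=1$.}
\end{equation}
Let $G=\PGL_2$ and let $\A$ be the adeles of $F$. For a cuspidal automorphic representation $\pi$ of $G(\A)$ of conductor $\Sig$ set
\begin{align*}
\sL_{F'/F}(\pi,s)&=|\omega_X|^{-2s}q^{(\rho+N)s}\,L(\pi,s+\tfrac12)\,L(\pi\otimes\eta,s+\tfrac12),\\
\widetilde L_\Sig(\pi)&=\prod_{n_x\ge2}(1-q_x^{-1})\,L(\pi_x\times\widetilde\pi_x,1)=\prod_{n_x\ge 2}L(\pi_x,\Ad,1),
\end{align*}
where $q_x=q^{d_x}$ and $d_x=\deg x$. We fix an isomorphism $\Qlbar\cong\C$ and omit Tate twists.

\begin{theorem}[{cf.\ \cite[Theorem 1.1]{Bie26}}]\label{thm:main}
Assume \eqref{eq:heegner} and let $r\ge0$ satisfy $r\equiv\#\Si \bmod 2$. Then, for every $\pi$ of conductor $\Sig$ and all choices of $\mu$ and $\xi$,
\[
\frac{|\omega_X|\,q^{\rho/2-N}\,\widetilde L_\Sig(\pi)}{2(-\log q)^r\,L(\pi,\Ad,1)}\cdot\sL^{(r)}_{F'/F}(\pi,0)=\bigl(Z^\mu_\pi(\xi),Z^\mu_\pi(\xi)\bigr).
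\]
\end{theorem}

\begin{remark}
As in \cite[Theorem 1.2]{YZ19}, the value $L(\pi,\Ad,1)$ is divided out once. It appears in the formula, so we leave it out of $\sL_{F'/F}$, unlike \cite[\S2]{Bie26}. The statement in \cite{Bie26} leaves the normalization of $\widetilde L_\Sig(\pi)$ implicit. Ours is the one that results from the volume and the local norm in the proof of \cite[Proposition 2.3]{Bie26}. All constants are derived below.
\end{remark}

\subsubsection{The cycle and its $\pi$-component}
The pairing in the theorem is the cup product on $V=H^{2r}_c(\Sht,\Qlbar)$. Here $\Sht=\Sht'^{\,r}_G(\Sig;\xi)$ is the $\kbar$-stack of shtukas with naive $\Gamma_0(\Sig)$-level structure, $r$ legs in $X'$, and supersingular legs $\xi$ above $\Si$. Rank one shtukas on $X'$ and a discrete datum $\mu$ give the Heegner-Drinfeld class $Z=Z^\mu(\xi)\in V$. The definitions are recalled in Section \ref{sec:sht}.

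The spherical Hecke algebra $\sH$ away from $\Sig$ acts on $V$, and $\pi$ defines a character $\lambda_\pi$ of $\sH$. Let $V_\pi\subset V$ be its generalized eigenspace. As $V$ is in general infinite dimensional, the existence of a $\pi$-component of $Z$ requires an argument, which we also give.

\begin{theorem}\label{thm:projector}
The space $V_\pi$ is finite dimensional, and some $e_\pi\in\sH$ with $\lambda_\pi(e_\pi)=1$ acts on $V$ as a projector onto $V_\pi$.
\end{theorem}

It follows that $\ker e_\pi$ is the only Hecke-stable complement of $V_\pi$. Hence $Z^\mu_\pi(\xi):=e_\pi Z$ is the class considered in \cite{YZ19,Bie26}.

\subsection{Overview and proof strategy}

We compare two explicit sums. Three observations keep the comparison short.

First, $r$ legs cannot lie above $r+1$ different places. For suitable Hecke operators $f$, this removes the components of positive dimension from the intersection of $Z$ and $fZ$. On the analytic side it makes the singular orbital integrals vanish to order $r+1$. The same principle reduces Theorem \ref{thm:projector} to finite \'etale correspondences on single fibers.

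Second, a naive level structure is an isogeny. So $\Sht$ is open in a Hecke correspondence of square-free level, from which it inherits its basic properties.

Third, the Hecke correspondences are local complete intersections, so the multiplicity of an isolated intersection point is a length. In suitable coordinates the Frobenius terms in the equations have higher weight than the other terms, and they can be dropped.

Section \ref{sec:analysis} computes the orbital integrals and Section \ref{sec:sht} the intersection numbers. Section \ref{sec:coh} proves Theorem \ref{thm:projector} and then Theorem \ref{thm:main}.

\subsubsection{Relation to earlier work}
The comparison with Jacquet's relative trace formula \cite{Jac86} follows \cite{Zha12,YZ17}. We also take from \cite{YZ17,YZ19} the Eisenstein ideal, the splitting of an isogeny into a linear and an antilinear part, and the correspondence $E\mapsto E-y+\sigma y$ on divisors. Horocycles go back to Drinfeld \cite{Dri87}, and they are used for the spectral decomposition in \cite{YZ17,YZ19}. The moduli problem at deeper level, the fact that it is smooth, and the use of a ray class group are due to \cite{Bie26}.

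Removing self-intersections by degenerate test functions is familiar for one leg from \cite{YZZ13,Zha12,Qiu}. Our intersection formula has the shape of the one in \cite{GZ86}. For \'etale $\nu$ the divisor sums in it also occur in the rank one case of \cite{FYZ24}, where they come from sheaf theory. The categorical approach to higher derivatives in \cite{LW25,Wan25} concerns split groups without level structure and is not used here.

Apart from the classical theory of $\mathrm{GL}_2$ and the general formalism of cycles and \'etale cohomology, we quote only the foundational facts listed in \S\ref{sss:facts}.

\section{Periods, orbital integrals and the relative trace formula}\label{sec:analysis}

For a place $x$ let $\cO_x$, $\varpi_x$ and $v_x$ be the completed local ring, a uniformizer and the valuation. Put $\OO=\prod\cO_x$, and $\eta(x)=\eta_x(\varpi_x)$ for $x\notin R$. The coefficient of $x$ in a divisor $D$ is $D_x$. Let $K\subset G(\OO)$ consist of the matrices that are upper triangular modulo $\Sig$. We give $K$ and $\OO^\times$ volume $1$. Write
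\[
\dd(t)=\begin{pmatrix}t&0\\0&1\end{pmatrix},\qquad \nn(y)=\begin{pmatrix}1&y\\0&1\end{pmatrix},\qquad \nn_R=\prod_{x\in R}\nn(-\varpi_x^{-1})\in G(\A),\qquad c_R=\prod_{x\in R}\frac{\eta_x(\varpi_x)}{q_x-1}.
\]

\subsection{Periods of the newform}

Choose a rational differential without zeros or poles on $R$. It defines a character $\psi$ of $F\backslash\A$. Let $\delta$ be an idele with the same divisor and with $\delta_x=1$ for $x\in R$, so that $|\delta|=|\omega_X|$. Normalize the newform $\phi\in\pi^K$ so that its $\psi$-Whittaker function, for the probability measure on $F\backslash\A$, satisfies
\[
W(\dd(t))=\prod_xW_x(\delta_xt_x).
\]
Here $W_x$ is the local newvector in the Kirillov model for an unramified character, with $W_x(1)=1$. The form $\phi$ is then real valued.

We recall the following from \cite[\S2.4]{Sch02}. The function $W_x$ is supported on $\cO_x$, and its Mellin transform against an unramified character is the corresponding $L$-factor. It is $\mathbf 1_{\cO_x^\times}$ if $n_x\ge2$, and $|W_x(t)|=|t|$ on $\cO_x$ if $n_x=1$.

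\begin{proposition}\label{prop:periods}
With integrals over $F^\times\backslash\A^\times$, we have
\begin{align*}
\int\phi(\dd(t))|t|^s\,dt&=|\omega_X|^{-s}L(\pi,s+\tfrac12),\\
\int\phi(\dd(t)\nn_R)\eta(t)|t|^s\,dt&=c_R\,q^{\rho/2}\,|\omega_X|^{-s}L(\pi\otimes\eta,s+\tfrac12).
\end{align*}
Moreover $\|\phi\|^2=2q^N|\omega_X|^{-1}L(\pi,\Ad,1)/\widetilde L_\Sig(\pi)$.
\end{proposition}

\begin{proof}
These are the classical Hecke and Rankin-Selberg integrals, and we only track the constants. The first two unfold to products of local integrals, which gives the first formula. In the second, the factor at $x\notin R$ is $\eta_x(\delta_x)|\delta_x|^{-s}L(\pi_x\otimes\eta_x,s+\frac12)$, and $\eta_x(\delta_x)$ is the root number $\epsilon_x=\epsilon(\frac12,\eta_x,\overline\psi_x)$. At $x\in R$ only the units contribute, and they give the Gauss sum
\[
\int_{\cO_x^\times}\psi_x(-t/\varpi_x)\eta_x(t)\,dt=\frac{\eta_x(\varpi_x)}{q_x-1}\,q_x^{1/2}\epsilon_x .
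\]
Finally $\prod_x\epsilon_x=1$, since $L(\eta,s)=\zeta_{F'}(s)/\zeta_F(s)$.

For the norm, give $G(\OO)$ volume $1$ for the moment. The spherical Eisenstein series induced from $|t|^s$ has residue $|\omega_X|^{1/2}\Res_{s=1}\zeta_F/(2\zeta_F(2))$ at $s=1$. By unfolding, its integral against $|\phi|^2$ has residue
\[
|\omega_X|^{-1/2}\,\Res_{s=1}\zeta_F\cdot\frac{L(\pi,\Ad,1)}{\zeta_F(2)}\prod_{x\in\Sig}\frac{\zeta_x(2)\,\|W_x\|^2}{\zeta_x(1)L(\pi_x,\Ad,1)},\qquad \|W_x\|^2=\int_{F_x^\times}|W_x|^2.
\]
Here the integral over $G(\cO_x)$ drops out because this norm is $G(F_x)$-invariant. We have $\|W_x\|^2=\zeta_x(2)=L(\pi_x,\Ad,1)$ if $n_x=1$, and $\|W_x\|^2=1$ if $n_x\ge2$. Divide the second residue by the first and multiply by $[G(\OO):K]=q^N\prod_{x\in\Sig}\zeta_x(1)/\zeta_x(2)$.
\end{proof}

\subsection{The Eisenstein ideal and test functions}

The $\C$-algebra $\sH$ has a basis $h_D$ indexed by the effective divisors prime to $\Sig$. At $x\notin\Sig$ the function $h_D$ is the characteristic function of the image of the integral matrices with $v_x(\det)=D_x$. At $x\in\Sig$ it is that of $K_x$. We put $h_D=0$ if $D$ is not effective. The algebra $\sH$ is a polynomial ring in the $h_x$. For a set of places $Q$ disjoint from $\Sig$, let $\sH_Q$ be the subalgebra generated by the $h_x$ with $x\in Q$.

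Let $\Cl_\Sig=F^\times\backslash\A^\times/\{t\in\OO^\times: t\equiv1 \bmod\Sig\}$ be the ray class group. The \emph{Eisenstein ideal} $\cI$ is the kernel of
\[
a_{\Eis}\colon\sH\to\C[\Cl_\Sig],\qquad h_x\mapsto q_x[x]+[x]^{-1}.
\]
For $f\in\sH$ put $\KK_f(g,g')=\sum_{\gamma\in G(F)}f(g^{-1}\gamma g')$.

\begin{lemma}\label{lem:eis}
\begin{enumerate}
\item There is $f\in\cI\cap\sH_Q$ with $\lambda_\pi(f)=1$, where the finite set $Q$ can be chosen to avoid any given finite set of places.
\item There is $e\in\sH$ with $\lambda_\pi(e)=1$ such that $\KK_f(g,g')=\lambda_\pi(f)\phi(g)\phi(g')/\|\phi\|^2$ for all $f\in e\sH$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $Q'$ consist of all places outside $\Sig$ and the given set. These places generate $\Cl_\Sig$, so $\C[\Cl_\Sig]$ is integral over $a_{\Eis}(\sH_{Q'})$. If $\lambda_\pi$ vanished on $\cI\cap\sH_{Q'}$, it would therefore agree on $\sH_{Q'}$ with $\chi\circ a_{\Eis}$ for a character $\chi$ of $\Cl_\Sig$. But a cuspidal representation does not share almost all Satake parameters with a representation induced from Hecke characters \cite[Theorem 4.4]{JS81}.

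(2) Let $\Phi$ be any function on $G(F)\backslash G(\A)/K$, with constant term $\Phi_0$. For $g\in G(\OO)$ the function $t\mapsto\Phi_0(\dd(t)g)$ factors through $\Cl_\Sig$, and $\sH$ acts on these functions through $a_{\Eis}$. So $\cI$ maps every $\Phi$ to a cusp form. The cusp forms of level $K$ form a finite dimensional semisimple $\sH$-module, whose $\lambda_\pi$-eigenspace is $\C\phi$ by strong multiplicity one. Hence a suitable multiple $e$ of the element in (1) has $\lambda_\pi(e)=1$ and maps every $\Phi$ into $\C\phi$. For $f\in e\sH$ the symmetric kernel $\KK_f$ is then a multiple of $\phi(g)\phi(g')$. Applying it to $\phi$ determines the multiple.
\end{proof}

\begin{definition}
An element of $\sH$ is \emph{regular} if it is a linear combination of functions
\begin{equation}\label{eq:regular}
\sum_{I\subset Q}(-1)^{\#I}h_{D-2I}=h_{D^Q}\prod_{x\in Q}\bigl(h_{D_xx}-h_{(D_x-2)x}\bigr).
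\end{equation}
Here $Q$ is a set of $r+1$ inert places in the support of $D$, a subset $I$ is viewed as a reduced divisor, and $D^Q$ is the part of $D$ prime to $Q$.
\end{definition}

\begin{lemma}\label{lem:enough}
Let $\sH/\mathfrak a$ be a finite dimensional local quotient with residue character $\lambda_\pi$, and let $e\in\sH$ satisfy $\lambda_\pi(e)\ne0$. Then there is a regular $f\in e\sH$ with $f\equiv1\bmod\mathfrak a$.
\end{lemma}

\begin{proof}
Choose a finite set $Q_1$ such that $\sH_{Q_1}$ contains $e$ and surjects onto $\sH/\mathfrak a$. Choose a set $Q$ of $r+1$ inert places outside $Q_1$ and $\Sig$. For $x\in Q$, the character $\lambda_\pi$ cannot vanish on both $h_x$ and $h_{2x}-1=h_x^2-q_x-1$. Let $f_x$ be one of the two on which it does not vanish. Then $e\prod f_x$ is a unit modulo $\mathfrak a$, and we multiply it by an inverse taken from $\sH_{Q_1}$.
\end{proof}

\subsection{Orbital integrals}

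Given $D$ and $b\in F\setminus\{0,-1\}$, we put throughout
\begin{equation}\label{eq:AB}
a=b+1,\qquad u=b/a,\qquad A=\dv(a)+D+R,\qquad B=\dv(b)+D+R-\Sig .
\end{equation}
For $x\in R$ we have $A_x=0$ if and only if $B_x=0$, and then $u\equiv1\bmod\varpi_x$. Set $\Orb(b,h_D,s)=0$ unless $A$ and $B$ are effective. This leaves finitely many $b$, and for them we set
\begin{equation}\label{eq:orb}
\Orb(b,h_D,s)=\prod_{x\notin R}\Bigl(\sum_{i=0}^{A_x}\eta(x)^i\Bigr)\Bigl(\sum_{j=0}^{B_x}\eta(x)^jq_x^{(B_x-2j)s}\Bigr)\prod_{x\in R,\ B_x>0}\bigl(q_x^{B_xs}+\eta_x(u)q_x^{-B_xs}\bigr).
\end{equation}
Extend this linearly to $\sH$ and put $\Orb(f,s)=\sum_b\Orb(b,f,s)$.

\begin{proposition}\label{prop:rtf}
Let $e$ be as in Lemma \ref{lem:eis}(2) and let $f\in e\sH$ be regular. Then
\[
\Orb(f,s)=(-1)^r\lambda_\pi(f)\,\frac{q^{\rho/2}}{\|\phi\|^2}\,\sL_{F'/F}(\pi,s)+O(s^{r+1}).
\]
\end{proposition}

\begin{proof}
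Consider
\[
\JJ(f,s)=\iint_{(F^\times\backslash\A^\times)^2}\KK_f\bigl(\dd(t_1),\dd(t_2)\nn_R\bigr)\,|t_1t_2|^s\,\eta(t_2)\,dt_1\,dt_2 ,
\]
understood as the sum of the integrals over the compact sets where $(\deg t_1,\deg t_2)$ is fixed. By Lemma \ref{lem:eis}(2) and Proposition \ref{prop:periods} it equals $\lambda_\pi(f)c_Rq^{\rho/2-(\rho+N)s}\sL_{F'/F}(\pi,s)/\|\phi\|^2$. So it suffices to show, for each function $f$ of the form \eqref{eq:regular}, that the sum is finite and
\begin{equation}\label{eq:geomside}
\JJ(f,s)=(-1)^rc_R\,q^{-(\rho+N)s}\Orb(f,s)+O(s^{r+1}).
\end{equation}
We unfold along the double cosets of the diagonal torus in $G(F)$. The function $b=\gamma_{12}\gamma_{21}/\det\gamma$ is constant on them. Each $b\ne0,-1$ gives one free double coset, and there are six other double cosets.

\emph{The terms with $b\ne0,-1$.} Put $g=\dd(t_1)^{-1}\gamma\,\dd(t_2)$. By the product formula the weight $|t_1t_2|^s\eta(t_2)$ equals $|g_{21}/g_{12}|^s\eta(g_{21}/g_{22})$. We compute the local integrals for $h_D$, scaling $g$ so that $v_x(\det g)=D_x$.

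Let $x\notin R$. The cosets of $(\cO_x^\times)^2$ in the support are given by
\[
v_x(g_{11})=A_x-i,\quad v_x(g_{22})=i,\quad v_x(g_{12})=B_x-j,\quad v_x(g_{21})=n_x+j,
\]
with $0\le i\le A_x$ and $0\le j\le B_x$. Their sum is $\eta(x)^{n_x}q_x^{-n_xs}$ times the factor in \eqref{eq:orb}.

Let $x\in R$ and put $g'=g\diag(1,\varpi_x)$. The weight of $g$ is $\eta_x(\varpi_x)q_x^{-s}$ times that of $g'$, and we have $v_x(g'_{11}g'_{22})=A_x$ and $v_x(g'_{12}g'_{21})=B_x$. The matrix $g\,\nn(-\varpi_x^{-1})$ is integral if and only if $g'$ is integral and its two columns are congruent modulo $\varpi_x$. On cosets where $g'\equiv0$, the integral of $\eta_x(t_2)$ over the units vanishes. Otherwise the congruence fixes $t_2$ modulo $1+\varpi_x\cO_x$, which gives the volume $1/(q_x-1)$. If $B_x=0$, all entries are units, the congruences for the two rows are equivalent because $u\equiv1$, and $g'$ has weight $1$. If $B_x>0$, exactly one row consists of units. The weight of $g'$ is $q_x^{B_xs}$ if it is the second row, and $\eta_x(u)q_x^{-B_xs}$ if it is the first.

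Since $\prod_x\eta(x)^{n_x}=(-1)^{\#\Si}=(-1)^r$, these terms give the main term of \eqref{eq:geomside}.

\emph{The other terms.} Let $w$ be the Weyl element. As $X'$ is geometrically connected, $\eta$ is nontrivial on idele classes of degree zero. So $\gamma=1$ and $\gamma=w$ contribute zero in each bidegree, by integrating over their stabilizers $t_1=t_2^{\pm1}$.

For $\gamma=\nn(1)$ put $t=t_2/t_1$ and $y=1/t_2$. The generating series of the contributions of all bidegrees is
\[
\iint_{(\A^\times)^2}f\bigl(\dd(t)\nn(y)\nn_R\bigr)\,\eta(y)|t|^{s_1}|y|^{s_2}\,dt\,dy .
\]
Here $t$ stays in a compact set, and the integral over $y$ is a Tate integral. So the series is the polynomial $L(\eta,s_2)$ times a finite product of local Laurent polynomials. In particular it is a finite sum. At an inert place the local factor of $h_{mx}$ has the value $\sum_{i=0}^m(-1)^i$ at the origin, which for $m\ge-1$ depends only on the parity of $m$. Thus each of the $r+1$ places of $Q$ contributes a factor vanishing at the origin, and the term is $O(s^{r+1})$.

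The remaining double cosets are those of $w\nn(1)$, $\nn(1)w$ and $w\nn(1)w$. The same argument applies after inverting $t_1$ or $t_2$, since the factors of $f$ at $Q$ are bi-invariant under $w$.
\end{proof}

\section{Moduli spaces of shtukas and intersections of special cycles}\label{sec:sht}

\subsection{Shtukas with naive level structure}

We work over $\kbar$. For a $\kbar$-scheme $S$ put $X_S=X\times_kS$, and let $\tau$ denote pullback by $\mathrm{id}\times\mathrm{Fr}_S$. We identify points with their graphs.

\subsubsection{The discrete data}
The datum $\xi$ consists of a point $\xi_x\in X'(\kbar)$ above each $x\in\Si$. The datum $\mu$ consists of signs $\mu_1,\dots,\mu_r$, signs $\mu_x$ for $x\in\Si$, and a place $\mu_f(x)$ of $X'$ above each $x\in\Sf$. Choose integers $c_x$ such that
\[
D'_\infty=\sum_{x\in\Si}\bigl(\mu_x\xi_x+c_x(\xi_x+\sigma\xi_x)\bigr)
\]
has degree $\sum\mu_i$, and put $D_\infty=\frac12\nu_*D'_\infty$. This is possible by the parity assumption, unless $\Si=\emptyset$ and $\sum\mu_i\ne0$. In that case we first change some of the $\mu_i$. Since $\cO(x'+\sigma x')$ comes from $X$, such a change only moves the cycle by the involution $\sigma$ on the $i$-th leg, which respects the Hecke action and the pairing.

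Let $\xi_x^+$ be $\xi_x$ if $\mu_x=1$ and $\sigma\xi_x$ otherwise, and put
\[
\frD=\sum_{x\in\Sf}n_x\mu_f(x)+\sum_{x\in\Si}\sum_{j=0}^{d_x-1}\tau^j\xi_x^+ .
\]
Since $\tau^{d_x}\xi_x=\sigma\xi_x$, we have
\begin{equation}\label{eq:frD}
\nu_*\frD=\Sig,\qquad \frD\cap\sigma\frD=\emptyset,\qquad \frD-\tau\frD=D'_\infty-\sigma D'_\infty .
\end{equation}

\subsubsection{The stacks}
A \emph{pair} is a map $\cE^\dagger=(\iota\colon\cE^-\to\cE)$ of rank two bundles on $X_S$ whose determinant has divisor $\Sig_S$. It is a naive $\Gamma_0(\Sig)$-level structure if its cokernel is invertible on $\Sig_S$, that is, if $\iota$ is nonzero at every point. This is automatic where $n_x=1$. The twist by $\frac12\nu(\xi_x)$ replaces a pair near $\nu(\xi_x)$ by $\cE\to\cE^-(\nu(\xi_x))$.

\begin{definition}
The stack $\oSht$ classifies legs $x'_1,\dots,x'_r\in X'(S)$ and chains of pairs
\[
\cE_0^\dagger\overset{f_1}{\dashrightarrow}\cE_1^\dagger\overset{f_2}{\dashrightarrow}\cdots\overset{f_r}{\dashrightarrow}\cE_r^\dagger\xrightarrow[\ \cong\ ]{\theta}(\tau\cE_0^\dagger)(D_\infty),
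\]
modulo twisting by the groupoid $\Pic_X(k)$. On both members of the pairs, $f_i$ is a modification of length one at $\nu(x_i')$, upward if $\mu_i=1$ and downward if $\mu_i=-1$. The open substack where all pairs are level structures is $\Sht=\Sht'^{\,r}_G(\Sig;\xi)$.

The Hecke correspondences $\oSht(h_D)$ and $\Sht(h_D)$ classify two such chains with the same legs and a morphism $\ph=(\ph_i)$ between them with $\dv(\det\ph_i)=D_S$, modulo simultaneous twisting.

The stack $\Sht_T$ classifies legs and line bundles $\cL_i=\cL_{i-1}(\mu_ix_i')$ on $X'_S$ with an isomorphism $\cL_r\cong(\tau\cL_0)(D'_\infty)$, modulo $\Pic_X(k)$. It maps to $\Sht$ by $\cE_i^\dagger=(\nu_*\cL_i(-\frD)\to\nu_*\cL_i)$. The class $Z$ is the push-forward of its fundamental class.
\end{definition}

\subsubsection{Facts we quote}\label{sss:facts}
\begin{enumerate}
\item[(F1)] \emph{Frobenius descent} \cite{Dri87,Var04}. Let $Y$ be a projective curve or a finite scheme over $k$. A vector bundle on $Y_S$ with an isomorphism to its $\tau$-pullback comes from $Y$, \'etale locally on $S$. The same holds for $\tau$-invariant sections and relative divisors.
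\item[(F2)] \emph{Lang's theorem} (see \cite[Corollary 4.3]{YZ19}). Rank one shtukas form a torsor over the space of legs under the $k$-points of the Picard stack. In particular $\Sht_T$ is proper and \'etale over $X'^r_{\kbar}$.
\item[(F3)] \emph{Hecke correspondences at square-free level} \cite[Proposition 3.9, Lemma 3.13]{YZ19}. If $\Sf=\emptyset$, then $\Sht$ is a separated Deligne-Mumford stack locally of finite type. The two projections of $\Sht(h_D)$ are representable and proper, and they are finite \'etale where the legs avoid $D$. The fibers of $\Sht(h_D)$ over the space of legs have dimension at most $r$.
\end{enumerate}

\subsubsection{Geometric properties}

\begin{proposition}\label{prop:geometry}
The assertions of \textup{(F3)} hold for $\oSht$ and $\Sht$ at every level $\Sig$. Moreover $\Sht$ is smooth and $\Sht(h_D)$ is a local complete intersection, both of pure dimension $2r$.
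\end{proposition}

\begin{proof}
Let $\Sht_\infty$ be the stack of level $\Si$. The divisors $\Si$, $\Sig-\Si$ and $D$ are pairwise disjoint. So a map whose determinant has their sum as its divisor factors accordingly, uniquely and in any order. Hence
\[
\oSht=\Sht_\infty(h_{\Sig-\Si}),\qquad \oSht(h_D)=\Sht_\infty(h_{\Sig-\Si+D}),
\]
and the projections of $\oSht(h_D)$ are base changes of those of $\Sht_\infty(h_D)$. As $\ph$ is an isomorphism near $\Sig$, the stack $\Sht(h_D)$ is the preimage of $\Sht$ under either projection. This proves the first assertion.

Let $\Bun$ be the smooth stack of bundles with level structure. A modification of a point of $\Bun$ is given by a leg and by lines $\ell^-$, $\ell$ in the fibers of $\cE^-$, $\cE$ with $\iota(\ell^-)\subset\ell$. Away from $\Sig$ these data form a $\PP^1$-bundle over $X'$. Near a point of multiplicity $n$ the cover $\nu$ is \'etale, and we may write $\iota=\diag(1,t^n)$ for a local coordinate $t$. For $\ell^-=[u_1:v_1]$ and $\ell=[u_2:v_2]$ the condition is
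\[
u_1v_2=t^nv_1u_2 .
\]
This surface is smooth except at $t=u_1=v_2=0$ when $n\ge2$. There the modified map is $\diag(t,t^{n-1})$, which is not a level structure. So the stack of chains is smooth of relative dimension $2r$ over $\Bun$ via its last term. Since Frobenius has zero differential, imposing $\theta$ is a transversal intersection \cite[Lemme 2.13]{Laf18}. Thus $\Sht$ is smooth of dimension $2r$.

Let $H$ be the stack of injections $\ph\colon\cE^\dagger\to\cE'^\dagger$ of colength $\deg D$ between points of $\Bun$ that are isomorphisms along $\Sig$. It is open in a relative Quot scheme of torsion quotients over $\Bun$, hence smooth. Where the leg avoids $\dv(\det\ph)$, a modification of $\ph$ is just a modification of $\cE'^\dagger$. Where it avoids $\Sig$, a modification is given by the single equation $\ph(\ell)\subset\ell'$ in a $\PP^1\times\PP^1$-bundle over $X'$. So the stack of chains in $H$ is locally cut out by some number $c$ of equations in a smooth stack of dimension $\dim H+2r+c$.

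Imposing $\theta$ is a base change along a map $H\to H\times H$ of smooth stacks. The result is therefore locally cut out by $c'$ equations in a smooth stack of dimension $2r+c'$. By (F1), applied to $\dv(\det\ph)$, it contains $\Sht(h_D)$ as an open and closed substack. Since $\dim\Sht(h_D)\le2r$, the last assertion follows.
\end{proof}

\subsubsection{Hecke action}
The fundamental class of $\Sht(h_D)$ is a cohomological correspondence on $\Sht$ over $X'^r$, and it defines the action of $h_D$ on $V$ (see \cite[Appendix A]{YZ17} for the formalism). This is an action of the ring $\sH$. Indeed, the composite of the classes for $D$ and $D'$ is a $2r$-cycle on $\Sht(h_{D+D'})$. By the bound on fiber dimensions it is determined where the legs avoid $D+D'$, and there it is computed by the usual count of lattices. The action is self-adjoint, because passing to the adjugate $\cE'\to\cE(D)$ of $\ph$ exchanges the two projections.

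\subsection{Isogenies between Heegner-Drinfeld points}

Let $\cL$ and $\cL'$ be line bundles on $X'_S$. Note that $\sigma^*\cL|_{R'}=\cL|_{R'}$.

\begin{lemma}\label{lem:alphabeta}
\begin{enumerate}
\item The maps $\ph\colon\nu_*\cL\to\nu_*\cL'$ correspond, via $\ph=\alpha+\beta\sigma$, to the pairs $\alpha\colon\cL\to\cL'(R')$, $\beta\colon\sigma^*\cL\to\cL'(R')$ with $(\alpha+\beta)|_{R'}=0$. We have $\det\ph=\Nm\alpha-\Nm\beta$.
\item Let $C$ be $\frD$ or a point of $X'(S)$. Then $\ph$ maps $\nu_*\cL(-C)$ into $\nu_*\cL'(-C)$ if and only if $\beta|_C=0$.
\item Any $\beta\colon\sigma^*\cL\to\cL'(R')$ with $\beta|_C=0$ induces a map $\sigma^*(\cL(-C))\to\cL'(R'-C)$. The two maps restrict to the same section of $\cL^{-1}\otimes\cL'(R')$ on $R'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Locally on $X_S$ we trivialize both bundles and write $\nu_*\cO=\cO\oplus z\cO$ with $\sigma z=-z$, so that $z$ is an equation of $R'$. Then (1) follows from $\ph(1)=\alpha+\beta$ and $\ph(z)=z(\alpha-\beta)$.

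If $h$ is an equation of $C$, then $\ph(hl)=h\ph(l)+(\sigma h-h)\beta\,\sigma l$. So (2) follows once $(\sigma h-h)/z$ is a unit along $C$. Away from $R'$ this holds because $C$ and $\sigma C$ are disjoint. Where $C$ meets $R'$ we may take $h=z-c$ with $c\in\cO_S$, and the quotient is $-2$. In the latter case, if $z\beta=(z-c)P$, then the induced map has $z\beta=(-z-c)P$. These agree at $z=0$, which proves (3).
\end{proof}

The number $(Z,h_DZ)$ is the degree of the refined pullback of $[\Sht(h_D)]$ to the proper stack
\[
\cM_D=(\Sht_T\times\Sht_T)\times_{\Sht\times\Sht}\Sht(h_D).
\]
This stack classifies two rank one shtukas $(\cL_i)$, $(\cL'_i)$ with the same legs and a morphism $\ph_i=\alpha_i+\beta_i\sigma$ between their images with determinant $D$, modulo simultaneous twisting by $\Pic_X(k)$. The section $b=\Nm\beta_i/\det\ph_i$ of $\cO(D+R)$ is independent of $i$ and $\tau$-invariant. By (F1) we obtain a decomposition
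\[
\cM_D=\coprod_{b\in H^0(X,\cO(D+R))}\cM_{D,b},
\]
and on $\cM_{D,b}$ we have $\Nm\alpha_i/\det\ph_i=b+1=a$.

\subsection{Intersection numbers as lengths}

The following computation is the core of the proof.

\begin{proposition}\label{prop:length}
For $b\ne0,-1$, the stack $\cM_{D,b}$ is a finite scheme of length $(\log q)^{-r}\frac{d^r}{ds^r}\Orb(b,h_D,s)\big|_{s=0}$.
\end{proposition}

\begin{proof}
We use the notation \eqref{eq:AB}.

\emph{Step 1: passage to divisors.} The $\alpha_i$ all agree and are $\tau$-invariant. So their divisor $A'$ is locally constant and defined over $k$, with $\nu_*A'=A$. If $A$ is effective, there are $\prod_{x\notin R}\sum_{i=0}^{A_x}\eta(x)^i$ such effective divisors, and otherwise there are none. Fix one, let $\cM$ be the corresponding part of $\cM_{D,b}$, and use $\alpha$ to identify $\cL'_i(R')=\cL_i(A')$.

Now $\beta_i$ is a section of $\sigma^*\cL_i^{-1}\otimes\cL_i(A')$ whose norm is the rational function $u$. By Lemma \ref{lem:alphabeta}(2) we have $\dv\beta_i=\frD+E_i$ for effective relative divisors $E_i$. Let $y_i$ be $x_i'$ if $\mu_i=1$ and $\sigma x_i'$ otherwise. Then
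\begin{equation}\label{eq:chain}
y_i\le E_i,\qquad E_{i-1}=E_i-y_i+\sigma y_i,\qquad E_r=\tau E_0,\qquad \nu_*E_0=B .
\end{equation}
The second relation holds because the $\beta_i$ agree as rational sections, and the last two follow from \eqref{eq:frD}. Near $R'$ the first is Lemma \ref{lem:alphabeta}(2). Elsewhere it follows from the second, since $y_i$ and $\sigma y_i$ are disjoint there. In particular $B$ must be effective.

Let $\cN$ be the scheme of solutions of \eqref{eq:chain}. It is projective with finitely many points, hence finite. Over $\cN\times_{X'^r}\Sht_T$ the line bundle
\[
\cK=\sigma^*\cL_i^{-1}\otimes\cL_i(A'-\frD-E_i)
\]
is independent of $i$ and is identified with $\tau\cK$. A $\tau$-invariant trivialization $\beta$ of $\cK$ gives sections $\beta_i$. By Lemma \ref{lem:alphabeta}(3) their restrictions to $R'$ agree, and so are $\tau$-invariant. By parts (1) and (2) of that lemma, $\cM$ classifies those $\beta$ for which
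\begin{equation}\label{eq:conditions}
\Nm\beta=u\qquad\text{and}\qquad(\alpha+\beta_0)|_{R'}=0 .
\end{equation}
By (F1), the invariant trivializations are \'etale over the base and these two conditions are open and closed. Together with (F2), this shows that $\cM\to\cN$ is \'etale.

\emph{Step 2: the fibers.} Fix a point of $\cN(\kbar)$ and let $r_x$ be the number of its legs above $x$. We claim that its fiber is a set with
\begin{equation}\label{eq:fiber}
\prod_{x\in R,\ B_x>0}\bigl(1+(-1)^{r_x}\eta_x(u)\bigr)
\end{equation}
elements. Choose a shtuka $(\cL_i)$ with the given legs, and descend $\cK$ to $X'$. The other choices are the twists by $\cP\in\Pic_{X'}(k)$, which replace $\cK$ by $\cK\otimes\cP\otimes\sigma^*\cP^{-1}$.

Let $\kappa$ be a generator of $\cK$ above a place $x$. If $x\notin R$, then $\Nm\kappa/u$ is a unit, hence a local norm. If $x\in R$, take a uniformizer $z$ above $x$ with $\sigma z=-z$. At a geometric point $y$ above $x$ write
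\[
\kappa=c_i\,z^{B_x-A_x}\,l_i/\sigma l_i ,
\]
with $l_i$ a generator of $\cL_i$ and $c_i$ a unit. The value $c_i(y)$ does not depend on $l_i$. It equals $-c_{i-1}(y)$ if the $i$-th leg is $y$, and $c_{i-1}(y)$ otherwise. Also $c_r(\tau y)=c_0(y)^q$. Going once around the Frobenius orbit gives $c_0(y)^{q_x-1}=(-1)^{r_x}$. Now $\Nm\kappa$ is a power of $\Nm z$ times a unit with residue $c_0(y)^2$, so $\eta_x(\Nm\kappa)=(-1)^{r_x}$.

By the Hasse norm theorem, $\cK$ therefore has a rational section $\kappa_0$ of norm $u$ if and only if $\eta_x(u)=(-1)^{r_x}$ for all $x\in R$. If $B_x=0$, both sides are $1$. If the condition fails, the fiber is empty, as claimed.

Suppose that it holds. By Hilbert 90, any $\beta$ of norm $u$ is $\kappa_0\,p/\sigma p$ for a rational section $p$ of $\cP$, unique up to $F^\times$. So, modulo $\Pic_X(k)$, the groupoid of $(\cP,\beta)$ with $\Nm\beta=u$ is the set of divisors $P=\dv p$ on $X'$ satisfying
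\[
\dv\kappa_0+P-\sigma P=0,
\]
modulo pullbacks from $X$. This set is nonempty because $\nu_*\dv\kappa_0=0$. It is a torsor under $\bigoplus_{x'\in R'}(\Z/2)x'$. Adding $x'$ to $P$ changes the sign of $\beta_0|_{x'}$ and no other value on $R'$. The second condition in \eqref{eq:conditions} is automatic where $B_x>0$, since $\alpha$ and $\beta_0$ both vanish there. Where $B_x=0$ we have $\beta_0^2=u=1$ at $x'$, and the condition selects one of the two signs. This proves \eqref{eq:fiber}.

\emph{Step 3: the local rings.} We claim that $\cN$ has length $\prod_{i=1}^r\mult_{y_i}(E_i)$ at a given point. For each place $x$ of $B$ choose $z\in F'$ that is a uniformizer above $x$ and satisfies $\sigma z=\pm z$. Near a geometric point $y$ above $x$, a deformation of $E_i$ is the divisor of a Weierstrass polynomial $z^m+\sum_{j=1}^m e_{i,y,j}z^{m-j}$. Give $e_{i,y,j}$ weight $j$ and $z(y_i)$ weight $1$.

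Deformations satisfying the first two conditions in \eqref{eq:chain} are represented by the completion of a graded ring $\cR$. It arises from the polynomial ring $\kbar[e_{r,y,j}]$ by adjoining in turn $z(y_r),\dots,z(y_1)$, where $z(y_i)$ is a root of a homogeneous monic polynomial of degree $\mult_{y_i}(E_i)$. Thus $\cR$ is free over the polynomial ring, and the $e_{r,y,j}$ form a regular sequence in $\cR$ of colength $\prod\mult_{y_i}(E_i)$.

The third condition reads
\[
e_{r,\tau y,j}-e_{0,y,j}^q=0 .
\]
Since $qj>j$, the initial forms of these equations are that regular sequence. They therefore generate the initial ideal, and the colength is the same. The fourth condition is then automatic, because $\nu_*E_0$ is $\tau$-invariant. This proves the claim.

\emph{Step 4: summation.} A point of $\cN$ is a shuffle of chains supported above single places, and the weights in Steps 2 and 3 are products over places. Hence the length of $\cM$ is the $r$-th derivative at $t=0$ of the product of the local exponential generating series.

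For $\bar x\in X(\kbar)$ let $W_{\bar x}$ be the vector space with basis $\nu^{-1}(\bar x)$. We view the effective divisors $E$ with $\nu_*E=B_x x$ as monomials. They form a basis of $\bigotimes_{\bar x\mid x}\Sym^{B_x}W_{\bar x}$. The derivation $\partial$ extending $\sigma$ sends the monomial $[E]$ to $\sum_y\mult_y(E)[E-y+\sigma y]$. So the chains above $x$ with $n$ steps, weighted as in Step 3, are counted by $\Tr(\tau\partial^n)$. As $\tau$ permutes the tensor factors cyclically,
\[
\sum_n\Tr(\tau\partial^n)\frac{t^n}{n!}=\Tr\bigl(\tau^{d_x}\exp(d_xt\sigma)\bigm|\Sym^{B_x}W_{\bar x}\bigr).
\]
Put $t=s\log q$. For $x\notin R$ the eigenvalues on $W_{\bar x}$ are $q_x^s$ and $\eta(x)q_x^{-s}$, so the trace is $\sum_j\eta(x)^jq_x^{(B_x-2j)s}$. For $x\in R$ the trace is $q_x^{B_xs}$. If $B_x>0$, the extra weight $1+(-1)^n\eta_x(u)$ turns it into $q_x^{B_xs}+\eta_x(u)q_x^{-B_xs}$. Multiplying by the number of choices of $A'$ gives \eqref{eq:orb}.
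\end{proof}

\begin{theorem}[Key identity]\label{thm:key}
For every regular $f\in\sH$,
\[
(Z,fZ)=(\log q)^{-r}\,\frac{d^r}{ds^r}\Orb(f,s)\Big|_{s=0}.
\]
\end{theorem}

\begin{proof}
By Proposition \ref{prop:geometry}, $\cM_D$ is locally cut out by $4r$ equations in the Cohen-Macaulay stack $\Sht_T\times\Sht_T\times\Sht(h_D)$ of dimension $4r$. So the intersection multiplicity at an isolated point is its length \cite[Proposition 7.1]{Ful98}. By Proposition \ref{prop:length}, the terms with $b\ne0,-1$ add up to the right hand side.

It remains to see that $b=0,-1$ contribute nothing when $f$ has the form \eqref{eq:regular}. Composition with $\cE'\to\cE'(I)$ identifies $\Sht(h_{D-2I})$ with the closed substack of $\Sht(h_D)$ where all $\ph_i$ vanish along $I$. This respects the projections and the invariant $b$. So $f$ acts through the cycle
\[
\sum_{I\subset Q}(-1)^{\#I}[\Sht(h_{D-2I})]
\]
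on $\Sht(h_D)$. For $x\in Q$ let $\Omega_x$ be the substack where no leg lies above $x$ and $\ph$ vanishes along $x$. It is open by (F1). On $\Omega_x$ the terms for $I$ and $I\cup\{x\}$ cancel for each $I\not\ni x$, so the support of the cycle misses $\Omega_x$.

Now take a geometric point of $\cM_{D,0}$ or $\cM_{D,-1}$. There are only $r$ legs, so some $x\in Q$ has no leg above it. One of $\alpha,\beta$ is zero. The divisor of the other is nonzero above $x$, because $D_x>0$, and it is $\tau$-invariant there. As $x$ is inert, $\tau$ permutes the geometric points above $x$ transitively. So $\ph$ vanishes along $x$, and the point maps into $\Omega_x$.
\end{proof}

\section{The $\pi$-part of cohomology and the main theorem}\label{sec:coh}

For a rank two bundle let $\inst(\cE)$ be the maximum of $2\deg\cL-\deg\cE$ over its line subbundles $\cL$. The superscripts $\le n$ and $>n$ denote the open locus $\inst(\cE_0)\le n$, which is of finite type, and its closed complement. Thus $V=\varinjlim H^{2r}_c(\Sht^{\le n})$, with coefficients in $\Qlbar$ from now on. The correspondence $h_D$ changes $\inst(\cE_0)$ by at most $\deg D$.

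\subsection{Horocycles}

Fix legs $w\in X'^r(\kbar)$ and a subset $J\subset\{0,\dots,r\}\times\Sig(\kbar)$. Let $\cT=\cT_{w,J}$ be the reduced closed substack of the fiber $\oSht_w$ where $\iota_i(y)=0$ for all $(i,y)\in J$. We use these stacks in place of $\Sht_w$ because their defining conditions are linear in $\iota_i$.

Put $n_0=2g_X+2N+r$, and let $\cE_v$ run through the bundles $\cE_i$ and $\cE_i^-$. At a point of $\cT^{>n_0}$ each $\cE_v$ has instability greater than $2g_X+N$. Its maximal line subbundle $\cL_v$ is respected by all maps of the shtuka, and the extension
\[
0\to\cL_v\to\cE_v\to\cF_v\to0
\]
splits. After choosing splittings, $f_i$, $\iota_i$ and $\theta$ are upper triangular matrices. The \emph{diagonal part} of the point consists of the $\cL_v$, the $\cF_v$ and the diagonal entries. Let $c\colon\cF_0^-\to\cL_0$ be the upper right entry of $\iota_0$.

We call \emph{horocycle} a connected component of a reduced locally closed substack of $\cT^{>n_0}$ defined by fixing all the numbers $\inst(\cE_v)$.

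\begin{lemma}\label{lem:horo}
\begin{enumerate}
\item A horocycle is irreducible, and its compactly supported cohomology is concentrated in the top degree.
\item Two points lie in the same horocycle if, for some splittings, there is an isomorphism of their diagonal parts that matches the restrictions $c|_\Sig$.
\end{enumerate}
\end{lemma}

\begin{proof}
On a horocycle the $\cL_v$ form subbundles. The diagonal entries have divisors in a fixed finite set, so by Lang's theorem the diagonal part is constant, with a finite automorphism group.

Fix the diagonal part. The conditions on determinants are then satisfied. Each remaining condition defining $\cT$ bounds from below the order, at some point, of a product of matrices among $f_i^{\pm1}$, $\iota_i^{\pm1}$, $\tau\iota_0^{\pm1}$ and $\theta$. The upper right entry of such a product is a linear expression in the upper right entries of the $f_i,\iota_i,\theta$ and in $\tau c$. So the allowed tuples of entries form a closed subgroup $P$ of a vector group, and those with given $c$ form an affine subspace.

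Changes of splittings form the vector group $U=\prod_v\Hom(\cF_v,\cL_v)$. Hence a horocycle is a component of $[P_{\mathrm{red}}/(U\rtimes\Gamma)]$ with $\Gamma$ finite. The components of the smooth unipotent group $P_{\mathrm{red}}$ are affine spaces, which gives (1).

In (2) the difference of the two entries $c$ vanishes on $\Sig$. It therefore factors through $\cF_0^-\to\cF_0$, whose divisor is at most $\Sig$. After changing the splitting of $\cE_0$, the two points have the same $c$ and lie in one affine subspace.
\end{proof}

\begin{lemma}\label{lem:kill}
Let $Q$ be a finite set of places disjoint from $\Sig$ and from the legs $w$. Let $f\in\cI\cap\sH_Q$ be a combination of $h_D$ with $\deg D\le d$. Then $f\colon H^*_c(\cT^{>n})\to H^*_c(\cT^{>n+d})$ is zero for all $n\ge n_0$.
\end{lemma}

\begin{proof}
The algebra $\sH_Q$ acts on $\cT$ by finite \'etale correspondences. For an effective $D$ supported on $Q$, let $U_D$ be the push-out of all $\cE_v$ along $\cL_v\to\cL_v(D)$. It maps horocycles into horocycles, and it leaves the matrices unchanged as rational maps. Suppose that $D-D'=\dv(t)$ with $t\in F^\times$ and $t\equiv1\bmod\Sig$. Multiplication by $t$ on the $\cL_v$ identifies the diagonal parts of the two push-outs and preserves $c|_\Sig$. By Lemma \ref{lem:horo}(2), the effect of $U_D$ on the set of horocycles depends only on the class of $D$ in $\Cl_\Sig$.

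Let $x\in Q$ and let $C\subset\cT^{>n_0+d_x}$ be a horocycle. The $q_x+1$ neighbors under $h_x$ of a point $\cE$ of $C$ correspond to the $\tau$-stable lines in $\cE|_x$. The line $\cL|_x$ gives $U_x\cE$, up to twist. The other $q_x$ lines give the subshtukas $\cE'$ with $\cL'_v=\cL_v(-x)$ and $\cF'_v=\cF_v$, which are the preimages of $\cE$ under $U_x$. Thus $U_x^{-1}C\to C$ is finite \'etale of degree $q_x$.

A splitting of $\cE'_v$ differs from a fixed splitting of $\cE_v$ by a map $\cF_v\to\cL_v$. Since $\inst(\cE'_v)>2g_X+N$, Riemann-Roch lets us choose it so that this map vanishes on $\Sig$. Then all the $\cE'$ have the same $c|_\Sig$, so they lie in one horocycle. Hence $U_x^{-1}C$ is a single horocycle. For the closures we obtain the identity of cycles
\[
h_x[\overline C]=q_x[\overline{U_xC}]+[\overline{U_x^{-1}C}].
\]
So $f$ acts through $a_{\Eis}(f)=0$ on the cycles $[\overline C]$ with $C\subset\cT^{>n+d}$. For every class $\gamma\in H^*_c(\cT^{>n})$ and every such $C$ it follows that
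\[
\int_{\overline C}f\gamma=\int_{f[\overline C]}\gamma=0 .
\]

Finally, a class in $H^*_c(\cT^{>n+d})$ whose integrals over all $\overline C$ vanish is zero. Indeed, it comes from an open substack $\sum_v\inst(\cE_v)\le m$. The closed part where equality holds is a finite disjoint union of horocycles. By Lemma \ref{lem:horo}(1) the class restricts to zero on this part, so we may lower $m$ and conclude by induction.
\end{proof}

\subsection{Finiteness under the Hecke action}

\begin{proof}[Proof of Theorem \ref{thm:projector}]
Let $f$, $Q$ and $w$ be as in Lemma \ref{lem:kill}. The complement of $\Sht_w$ in $\oSht_w$ is the union of the $\cT_{w,J}$ with $\#J=1$. Inclusion-exclusion gives a spectral sequence from the $H_c^*(\cT_{w,J}^{>n})$ to $H^*_c(\Sht_w^{>n})$. It is compatible with the \'etale correspondences and has at most $m=(r+1)N+1$ columns. So $f^m$ is zero as a map $H_c^*(\Sht_w^{>n_0})\to H_c^*(\Sht_w^{>n_1})$, where $n_1=n_0+md$. By excision,
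\begin{equation}\label{eq:bounded}
f^mH^*_c(\Sht_w)\subset\operatorname{im}\bigl(H^*_c(\Sht_w^{\le n_1})\to H^*_c(\Sht_w)\bigr).
\end{equation}
The numbers $m$ and $n_1$ do not depend on $w$.

By Lemma \ref{lem:eis}(1), choose $f_j\in\cI\cap\sH_{Q_j}$ with $\lambda_\pi(f_j)=1$ for $0\le j\le r$, where the $Q_j$ are pairwise disjoint. Any $r$ legs avoid one of the $Q_j$. So $X'^r_{\kbar}$ is stratified by the loci $Y_j$ where $Q_j$ is the first set avoided. Let $\Pi^{\le n}\colon\Sht^{\le n}\to X'^r_{\kbar}$ be the map to the legs and put
\[
\cG^{i}_j=\varinjlim_n\,(R^i\Pi^{\le n}_!\Qlbar)|_{Y_j}.
\]
By the Leray spectral sequence, $V$ has a finite Hecke-stable filtration whose graded pieces are subquotients of the spaces $H^*_c(Y_j,\cG^i_j)$.

The category of constructible sheaves is noetherian, so the image of each term of the limit in $\cG^i_j$ is constructible. Applied to the stalks, \eqref{eq:bounded} shows that $f_j^m$ maps $\cG^i_j$ into one of these images. Hence $f_j^m$ has finite rank on $H^*_c(Y_j,\cG^i_j)$. Take one such operator for each graded piece. Their product $f$ has finite rank on $V$ and satisfies $\lambda_\pi(f)=1$.

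As $f$ is invertible on $V_\pi$, the space $V_\pi$ lies in the finite dimensional $\sH$-module $fV$. Choose $h\in\sH$ with $\lambda_\pi(h)=1$ that acts as $f^{-1}$ on $V_\pi$ and as zero on the other generalized eigenspaces of $fV$. Then $e_\pi=hf$ is the required projector.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $e$ be as in Lemma \ref{lem:eis}(2), and let $\mathfrak a$ be the intersection of $\ker\lambda_\pi$ with the annihilator of $V_\pi$. By Lemma \ref{lem:enough} there is a regular $f\in e\,e_\pi\sH$ with $f\equiv1\bmod\mathfrak a$. Then $\lambda_\pi(f)=1$, and $f$ acts on $V$ as the self-adjoint projector $e_\pi$. Theorem \ref{thm:key} and Proposition \ref{prop:rtf} give
\[
\bigl(Z^\mu_\pi(\xi),Z^\mu_\pi(\xi)\bigr)=(Z,fZ)=(\log q)^{-r}\frac{d^r}{ds^r}\Orb(f,s)\Big|_{s=0}=\frac{q^{\rho/2}}{(-\log q)^r\,\|\phi\|^2}\,\sL^{(r)}_{F'/F}(\pi,0).
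\]
Inserting the value of $\|\phi\|^2$ from Proposition \ref{prop:periods} gives the formula.
\end{proof}

\end{document}
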